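\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem*{claim}{Claim}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\tom}{\tilde{\omega}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the spectral diameter of K\"ahler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The spectral pseudometric on the universal cover of the Hamiltonian diffeomorphism group of a compact K\"ahler surface is shown to be unbounded, in characteristic zero, unless the surface is rational. The folklore conjecture that the diameter is infinite when the symplectic form vanishes on $\pi_2$ is proved for all K\"ahler surfaces, over every field. The proof converts a holomorphic bicanonical form into a continuum of disjoint heavy hypersurfaces.
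\end{abstract}
\maketitle

\section{Introduction}

Floer theory attaches to a closed connected symplectic manifold $(M,\omega)$ and a coefficient field a pseudometric $\gamma$ on the universal cover of $\mathrm{Ham}(M)$ \cite{Sch00,Oh05}. Following \cite{AACS25}, we call its diameter the \emph{spectral diameter} of $M$.\footnote{We work in real dimension four, where every symplectic manifold is semipositive and any coefficient field may be used. Our conventions are in Appendix \ref{sec:floer}.} It is finite for projective spaces \cite{EP03} and for certain Grassmannians \cite{AACS25}, because these contain enough holomorphic spheres to make the quantum cohomology a graded field. The main open problem concerns the opposite extreme; see \cite[p.\,300]{BHS21}, \cite{AACS25} and \cite{JK26}.

\begin{conjecture}\label{conj}
If $\omega$ vanishes on $\pi_2(M)$, then the spectral diameter is infinite.
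\end{conjecture}

The known cases start from a geometric object which is assumed to exist. This can be an autonomous flow without non-constant contractible closed orbits \cite{Ush13,KS21}, an incompressible Liouville domain with non-zero symplectic cohomology \cite{Mai24}, or a supply of disjoint heavy sets \cite{FZ25}. On a rigid manifold there is no evident candidate. For instance, a fake projective plane has $b_1=0$, has no degenerations, and has no real structure \cite{KK02}.

In this paper we construct such objects on K\"ahler surfaces. Our first result is:

\begin{theorem}\label{thm:aspherical}
Conjecture \ref{conj} holds for every compact K\"ahler surface, with any K\"ahler form and any coefficient field.
\end{theorem}

The argument does not use asphericity, and it shows that a bound on $\gamma$ determines the birational type:

\begin{theorem}\label{thm:rational}
A compact K\"ahler surface whose spectral diameter is finite, over a field of characteristic zero, is rational.
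\end{theorem}

Thus the spectral diameter is infinite for every K\"ahler form on a surface of general type, on a K3 or Enriques surface, or on any blow-up of these. Rationality is not sufficient for finiteness: the monotone $S^2\times S^2$ contains disjoint heavy sets \cite{EP09}.

By Castelnuovo's criterion, a K\"ahler surface which is not rational has either $b_1>0$ or a non-zero holomorphic section of $K^2$, the square of the canonical bundle. The first case falls under the known criteria. The second is handled by the following statement about the spectral invariant $c(1,-)$ of the unit.

\begin{theorem}\label{thm:main}
Let $(M,\omega)$ be a compact K\"ahler surface with $H^0(M,K^2)\ne0$. There is a smooth function $v:M\to\R$, whose image contains $[0,1]$, such that, over every field,
\[
c(1,h\circ v)=\min h\qquad\text{and}\qquad\gamma(h\circ v)=\max h-\min h
\]
for all smooth $h:\R\to\R$ with $h'$ supported in $[0,1]$.
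\end{theorem}

In particular, $C^\infty_c((0,1))$ with the oscillation norm embeds isometrically in the universal cover of $\mathrm{Ham}(M)$. By monotonicity of $c(1,-)$, the theorem also gives $c(1,H)\le\max_{v^{-1}(t)}H$ for each $0<t<1$ and each $H:M\to\R$. So the disjoint sets $v^{-1}(t)$, which are smooth hypersurfaces, are all heavy in the sense of \cite{EP09}. They take the place of the disjoint Lagrangians used in \cite{AACS25}.

For the rest of the paper, $Q$ is a non-zero holomorphic section of $K^2$, its zero set is $\Sigma$, and $U=M\setminus\Sigma$. The curve $\Sigma$ may be singular, non-reduced, or empty.

\subsection{Background}\label{sec:background}

Let $\kappa$ be a section of $K^m$, with $m$ even, and let $\ell$ be a Lagrangian plane at a point where $\kappa\neq0$. Evaluating $\kappa$ on a basis of $\ell$ gives a non-zero complex number $\kappa(\ell)$, well-defined up to a positive factor. Its argument is the \emph{phase} of $\ell$; see \cite{Sei00}.

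Consider an orbit $\phi^t(x)$ of a Hamiltonian flow which avoids the zeros of $\kappa$. We say it has \emph{bounded $\kappa$-phase} if, for some Lagrangian plane $\ell$ at $x$, a continuous branch of $\arg\kappa(d\phi^t\ell)$ is bounded for $t\ge0$. The Floer theory in this paper is contained in:

\begin{prop}\label{prop:floer}
Let $N\subset U$ be compact, and let $H:M\to\R$ satisfy:
\begin{enumerate}
\item $dH$ is supported in $N$, and $H=\min H$ on some non-empty open set;
\item every closed orbit in $N$, constant or not, has bounded $Q$-phase.
\end{enumerate}
Then $c(1,H)=\min H$ over every field.
\end{prop}

Hypothesis (2) bounds the indices of the orbits, and a Floer cylinder loses index each time it crosses a pluricanonical curve. Together these facts prevent any cylinder from ending at the minimum of $H$. The proof is in \S\ref{sec:proof-floer}.

\subsection{Hypersurfaces of bounded phase}

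Theorem \ref{thm:main} is obtained by combining Proposition \ref{prop:floer} with the following geometric result.

\begin{theorem}\label{thm:geometric}
There are a K\"ahler form $\omega'$ cohomologous to $\omega$ and a smooth function $v:M\to\R$ with the following properties. Each $t\in[0,1]$ is a regular value attained by $v$, and $N=v^{-1}([0,1])$ lies in $U$. For every smooth $h$, all orbits in $N$ of the $\omega'$-Hamiltonian flow of $h\circ v$ have bounded $Q$-phase.
\end{theorem}

\subsection{Sketch of proof of Theorem \ref{thm:geometric}}\label{sec:sketch}

The form $\Re\sqrt Q$ is defined up to sign on $U$. It is a second symplectic form there, and its wedge product with $\omega$ vanishes. We apply Donaldson's construction of approximately holomorphic sections to this second form. The zero set of the resulting section $s$ is almost Lagrangian for $\omega$, and the flow of $|s|$ near it resembles a geodesic flow in negative curvature.

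The first step tames the degeneration of $\sqrt Q$ along $\Sigma$. Blow up points over $\Sigma$ to obtain a surface $\tilde M$ in which the preimage $D=\bigcup D_i$ of $\Sigma$ has simple normal crossings, so that $U=\tilde M\setminus D$. If $Q$ vanishes to order $m_i\ge1$ along $D_i$, put $\alpha_i=1+m_i/2$.

Consider smooth coordinates $(z_1,z_2)$ on a polydisc in $\tilde M$ in which $D$ is $\{z_1=0\}$ or $\{z_1z_2=0\}$. For each coordinate $re^{i\theta}$ which defines a component $D_i$, substitute $\pm re^{i\alpha_i\theta}$, allowing both signs. We call the resulting multivalued map $\zeta$ to a polydisc a \emph{cone chart}, and write $G$ for its group of sign changes. Off $D$, the branches of $\zeta$ are local diffeomorphisms.

Three real two-forms are a \emph{positive triple} if the wedge product is positive definite on their span at each point, and this span is three-dimensional. An example is $(\omega,\Re\sqrt Q,\Im\sqrt Q)$ on $U$.

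\begin{lemma}\label{lem:cone}
There is a K\"ahler form $\tom$ on $U$ which, near any given compact subset of $U$, agrees with a K\"ahler form on $M$ cohomologous to $\omega$. For every $\eps>0$ there is a closed complex two-form $\Psi$ on $U$, two-valued with the same monodromy as $\sqrt Q$, such that:
\begin{enumerate}
\item $(\tom,\Re\Psi,\Im\Psi)$ is a positive triple, and $\Psi$ can be deformed to $\sqrt Q$ through two-valued forms with this property;
\item $\eta:=\Re\Psi$ satisfies $(\tom\wedge\eta)^2\le\eps^2(\tom\wedge\tom)(\eta\wedge\eta)$;
\item each point of $D$ has a cone chart in which the triple is pulled back from a smooth positive triple on the whole polydisc. There $G$ preserves $\tom$ and multiplies $\Psi$ by the product of the signs.
\end{enumerate}
\end{lemma}

Let $g$ be the metric on $U$ whose self-dual forms are spanned by the triple, scaled so that $\eta=g(J-,-)$ for an almost complex structure $J$. Both $\eta$ and $J$ are single-valued on the double cover of $U$ defined by $\sqrt Q$, and change sign under the deck involution.

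A \emph{Real line bundle} is a Hermitian line bundle with connection on this cover, with an antilinear involution covering the deck involution and preserving the metric and connection. Sections are required to be invariant, so their norms are functions on $U$. Locally we choose a sheet and forget the distinction.

\begin{lemma}\label{lem:section}
There is a constant $C$, depending only on the numbers $\alpha_i$ and not on $\eps$, with the following property. Let $R\ge C$ and let $k$ be sufficiently large in terms of $\eps$ and $R$. Then there is a Real line bundle with curvature $-i(k\eta+\nu_k)$, where the $\nu_k$ are $C^\infty$-bounded and supported in a fixed compact set. It has a section $s$ which satisfies, in the metric $kg$:
\begin{enumerate}
\item $|s|\ge1/2$ near $D$, and $s$ vanishes somewhere;
\item $|s|+|\nabla s|+|\nabla^2s|\le C$ and $|\bar\bd s|+|\nabla\bar\bd s|\le e^{-R^2/20}$;
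\item $|s|+|\bd s|\ge R^{-20}$.
\end{enumerate}
\end{lemma}

Put $N=\{R^{-50}\le|s|\le2R^{-50}\}$ and $u=\log|s|$. Let $n$ be the $kg$-gradient of $u$, which does not vanish on $N$ by (2) and (3). Define three vector fields tangent to the level sets of $u$:
\[
X=\text{the $\tom$-Hamiltonian vector field of $u$},\qquad V=Jn,\qquad W=JX-\frac{\langle JX,n\rangle}{|n|^2}\,n.
\]
The pair $(V,W)$ is defined up to a common sign. The flow of $X$ twists these two directions in opposite senses:

\begin{lemma}\label{lem:twist}
If $R$ is large, $\eps$ is small in terms of $R$, and $k$ is large in terms of both, then $\tom([X,V],V)>0>\tom([X,W],W)$ on $N$.
\end{lemma}

This produces an invariant cone field, and $\eta$ does not vanish on the Lagrangian planes inside the cone. Hence their phase cannot wind.

\subsection{Related work}

The closest precedent is the work of Bennequin and Le \cite{BL09}. They apply Donaldson's method to symplectic forms orthogonal to a K\"ahler form, in order to represent homology classes of certain projective surfaces by Lagrangians. We need two-valued forms, since $H^0(M,K)$ may vanish, and we allow arbitrary curves $\Sigma$ and arbitrary K\"ahler classes. We do not make the zero set of $s$ exactly Lagrangian; the open condition in Lemma \ref{lem:twist} is used instead.

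The peak sections are those of \cite{Don96}. Sections concentrated along an isotropic submanifold come from \cite{AGM01}, and real versions from \cite{Gay06}. Lemma \ref{lem:twist} is the bi-contact condition of \cite{Mit95,ET98}. Since the flow preserves volume, it makes our hypersurfaces Anosov. This alone would not suffice, as $\R^4$ contains Anosov hypersurfaces \cite{Bei26}; what we use is the control of the phase.

Index bounds relative to a divisor have been used to study heavy sets before; see \cite{BSV22}. For special irrational symplectic forms on elliptic surfaces, the criterion of \cite{Ush13} applies by \cite{Ush12}.

\subsection{Further questions}

Conjecture \ref{conj} remains open for non-K\"ahler four-manifolds and in higher dimensions. Our construction uses that a Lagrangian surface has codimension two, so that it can be approximated by the zero set of a section of a line bundle.

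\begin{question}
Is the spectral diameter infinite for every compact K\"ahler manifold with $H^0(M,K^2)\neq0$? Is every symplectic four-manifold of finite spectral diameter rational?
\end{question}

\section{Proofs of theorems and lemmas}

We twice use the following \emph{flattening} operation. Given holomorphic coordinates $z$ centred at a point, a K\"ahler form can be changed by $dd^c$ of a function supported in a small ball, so that it stays K\"ahler and becomes a multiple of the standard form near the centre. Indeed, there is a local potential $\psi\ge2a|z|^2$ with $\psi(0)=0$ and $a>0$. One replaces it by a regularized maximum of $\psi$ and $a|z|^2+b$, for a small $b>0$. After rescaling the coordinates, the form is standard near the centre.

Throughout, $\chi$ is a cut-off function equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$.

\subsection{Proof of Proposition \ref{prop:floer}}\label{sec:proof-floer}

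\subsubsection{A pluricanonical curve with normal crossings}

As $Q\neq0$, the surface $M$ is an iterated blow-up of a minimal surface $M_0$ of non-negative Kodaira dimension. For some even $m$, the linear system of $K^m$ on $M_0$ has no base points \cite{BHPV04}. Pluricanonical forms on $M$ and on $M_0$ are the same. By Bertini's theorem we can approximate $Q^{m/2}$ by a form $\kappa$ whose zero set in $M_0$ is smooth and misses the blown-up points. Its zero set $S$ in $M$ is the disjoint union of a smooth curve and the exceptional locus, so it has simple normal crossings.

Take $\kappa$ so close that $\kappa/Q^{m/2}$ has positive real part on $N$. Then $H$ is locally constant near $S$. Every closed orbit in $M\setminus S$ has bounded $\kappa$-phase, and so has mean index $\Delta_\kappa=0$; see \ref{F:index}.

\subsubsection{Perturbing the Hamiltonian}

On each component of $S$ choose a Morse function having a local minimum with value $0$ at every node. Flatten $\omega$ at all the critical points, in coordinates $(z,w)$ where $S$ is $\{z=0\}$ or $\{zw=0\}$. This does not change $c(1,H)$, because the Moser isotopy is supported where $H$ is locally constant. Adjust the Morse functions to be quadratic near their critical points, and equal to $|w|^2$ or $|z|^2$ near the nodes.

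Extend each function off its component by composing with the nearest-point projection and adding the squared distance. The extensions agree near the nodes. Extend further to a Morse function $f$ on $M$ with a unique global minimum $x_0\notin S$, near which $H=\min H$. Then:
\begin{itemize}
\item the Hamiltonian vector field of $f$ is tangent to each component of $S$;
\item near a critical point on $S$, for each branch $\{z=0\}$ of $S$, the function $f$ is $|z|^2$ plus a function of $w$.
\end{itemize}
Add constants so that $H(x_0)=f(x_0)=0$.

Let $B$ be an open neighbourhood of $S\cup\{x_0\}$ such that $H$ is locally constant near $\bar B$. Put $H'_t=H+\tau f+P_t$, where $\tau>0$ is small and $P_t$ is a much smaller perturbation, supported outside $B$, which makes $H'$ non-degenerate. Then $H'_t\ge0$, with equality only at $x_0$.

As $\tau\to0$, the one-periodic orbits of $H'$ accumulate on orbits of $H$, and the mean index is continuous. Near a point of $B$ the only orbits are critical points of $f$. So, for small $\tau$, each orbit $y$ of $H'$ is of one of two types:
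\begin{enumerate}
\item[(a)] $y$ lies in $M\setminus S$ and $|\Delta_\kappa(y)|<1$, whence $\deg_\kappa(y)>-1$;
\item[(b)] $y$ is a critical point of $f$ on $S$.
\end{enumerate}

\subsubsection{No cylinder ends at the minimum}

Choose a loop $J_t$ of compatible almost complex structures which equals the complex structure of $M$ near $S$ and is generic elsewhere.

\begin{claim}
No non-constant finite-energy Floer cylinder for $(H',J_t)$ has output $x_0$. No non-constant $J_t$-holomorphic sphere passes through $x_0$.
\end{claim}

\begin{proof}
Let $\mathbf u$ be such a cylinder, with input $y$. It is not contained in $S$. Since $J_t$ and the flow of $H'$ preserve the components of $S$, their products with $\R\times S^1$ are almost complex submanifolds in Gromov's graph construction. So the intersections of $\mathbf u$ with $S$ are isolated and positive \cite[Proposition 7.1]{CM07}.

In case (a), the index formula \eqref{eq:index} gives
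\[
\operatorname{ind}(\mathbf u)=-\deg_\kappa(y)-\tfrac2m\,\mathbf u\cdot\operatorname{div}\kappa<1.
\]
In case (b), $\mathbf u$ closes up to a sphere $\bar{\mathbf u}$. Near the input end, the coordinate $z$ normal to a branch of $S$ solves $\bd_sz+i\bd_tz+2\tau z=0$. Hence $e^{2\tau s}z$ is a holomorphic function of $\xi=e^{-2\pi(s+it)}$. It is $O(|\xi|^{-\tau/\pi})$, so it has no pole, and it is not identically zero. The local intersection number at $y$ is its order of vanishing, which is non-negative. Therefore $c_1(\bar{\mathbf u})=-\frac1m\bar{\mathbf u}\cdot\operatorname{div}\kappa\le0$, and
\[
\operatorname{ind}(\mathbf u)=-\operatorname{ind}_f(y)+2c_1(\bar{\mathbf u})\le0,
\]
where $\operatorname{ind}_f$ is the Morse index.

On the other hand, $\mathbf u$ passes near $x_0$, where $J_t$ is generic. So it is regular \cite{FHS95}, and translation invariance forces $\operatorname{ind}(\mathbf u)\ge1$. This is a contradiction.

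A simple sphere through $x_0$ has $c_1\le0$, again by positivity of intersections. The space of such spheres, with $t$ allowed to vary, is transversely cut out and has dimension $2c_1-3<0$ \cite[\S3.4]{MS12}. So it is empty.
\end{proof}

\subsubsection{Completing the proof}

Suppose $c(1,H')>0$. Let $J^\nu_t\to J_t$ be a sequence for which the Floer complex is defined. By \ref{F:unit}, the unit is represented by a cycle of action at least $0$ in which $x_0$, with its constant capping, has coefficient one. By assumption the unit also has a representative of positive action.

The difference is a boundary of action at least $0$ which contains $x_0$. By \ref{F:depth}, it has a primitive of action at least $-E$, with $E$ independent of $\nu$. So there is a non-constant cylinder $\mathbf u_\nu$ for $J^\nu_t$ with output $x_0$ and energy at most $E$.

Translate $\mathbf u_\nu$ so that it maps $\{s\le0\}$ into a small closed ball about $x_0$ and touches the boundary of the ball at $s=0$. A subsequence converges, modulo bubbling, to a Floer cylinder for $J_t$ with output $x_0$. By the Claim this cylinder is constant. So bubbling occurs, and some non-constant bubble passes through $x_0$. This contradicts the Claim.

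Thus $c(1,H')\le0$. Letting $\tau\to0$ gives $c(1,H)\le\min H$, and the opposite inequality always holds.\hfill$\square$

\subsection{Proof of Lemma \ref{lem:cone}}\label{sec:proof-cone}

\subsubsection{The K\"ahler form}

At a node of $D$, write $Q=a^2z_1^{m_1}z_2^{m_2}(dz_1\wedge dz_2)^2$ with $a$ a holomorphic unit. Replacing $z_1$ by
\[
z_1\Big(\int_0^1a(tz_1,z_2)\,t^{\alpha_1-1}dt\Big)^{1/\alpha_1}
\]
gives coordinates in which $\sqrt Q$ is a constant multiple of $dz_1^{\alpha_1}\wedge dz_2^{\alpha_2}$.

The usual construction of K\"ahler forms on blow-ups gives a K\"ahler form $\tom$ on $\tilde M$ which equals $\omega+dd^c\varphi$ off the exceptional locus, where $\varphi\to-\infty$ along that locus. Flatten $\tom$ at the nodes of $D$ in the coordinates just chosen. Replacing $\varphi$ by a regularized maximum of $\varphi$ and a very negative constant gives a K\"ahler form on $M$. It is cohomologous to $\omega$ and equals $\tom$ near any prescribed compact subset of $U$.

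\subsubsection{Linearizing along $D$}

Identify the normal bundle $N_i$ of $D_i$ with the orthogonal complement of $TD_i$. Let $r_i$ be its norm function and $\vartheta_i$ the angular form of its Chern connection. By the symplectic neighbourhood theorem, a neighbourhood of $D_i$ is identified with a disc bundle in $N_i$ on which
\[
\tom=\tom|_{D_i}+\tfrac12d(r_i^2\vartheta_i).
\]
The identification can be taken to have the identity as derivative along $D_i$, and to be the coordinate identification near the nodes. Note that $\tom$ is the sum of a horizontal and a vertical area form.

The leading coefficient of $Q$ along $D_i$ is a holomorphic section of $K_{D_i}^2\otimes N_i^{-2\alpha_i}$ which vanishes only at the nodes. Write it as $(\alpha_i\tau_i)^2$, and let $z$ be the tautological fibre coordinate. The two-valued form
\[
\Omega_i=d(z^{\alpha_i}\tau_i)=\nabla(z^{\alpha_i})\wedge\tau_i
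\]
is the product of a vertical and a horizontal one-form. Over a neighbourhood of the nodes it equals $\sqrt Q$.

Elsewhere, Taylor expansion shows that $|\sqrt Q|$ is comparable to $r_i^{\alpha_i-1}$, and that $\sqrt Q-\Omega_i=O(r_i^{\alpha_i})$. This uses that the derivative of the identification along $D_i$ is complex linear. Integration along the rays of $N_i$ gives $\sqrt Q-\Omega_i=d\beta_i$, where $\beta_i=O(r_i^{\alpha_i+1})$ and $\beta_i=0$ near the nodes. For small $\rho>0$, set
\[
\Omega=\sqrt Q-\sum_id\big(\chi(r_i/2\rho)\beta_i\big).
\]
Then $\Omega=\Omega_i$ on $\{r_i\le\rho\}$, and $|\Omega-\sqrt Q|=O(\rho)|\sqrt Q|$ uniformly on $U$.

\subsubsection{Changing the radial profile}

Choose a diffeomorphism $F_i$ of $(0,\infty)$ with $F_i(r)=r^{1/\alpha_i}$ near $0$ and $F_i(r)=r$ for $r\ge\rho/2$. Let $\Phi_i$ be the diffeomorphism of $U$ which applies $F_i$ to the radius in the fibres of $N_i$. These maps commute, since near a node they act on different coordinates. Let $\Psi$ be the pull-back of $\Omega$ by their composition.

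The maps preserve the horizontal and vertical directions, with their orientations. So on $\{r_i\le\rho\}$ the form $\Psi$ is still the product of a vertical and a horizontal one-form, and
\[
\tom\wedge\Psi=0,\qquad\Psi\wedge\Psi=0,\qquad\Psi\wedge\bar\Psi>0.
\]
Outside these sets $\Psi=\Omega$ is close to $\sqrt Q$. For small $\rho$ this proves (2) and the positivity of the triple. To deform $\Psi$ to $\sqrt Q$, first move the $F_i$ linearly to the identity, and then move $\Omega$ linearly to $\sqrt Q$. This proves (1).

For (3), work near a smooth point of $D$ in a unitary frame of $N_i$, and write $\vartheta_i=d\theta+A$ and $\zeta_1=r_ie^{i\alpha_i\theta}$. Close to $D_i$ we have
\begin{equation}\label{eq:model}
\Psi=d(\zeta_1\tau_i'),\qquad
\tom=\tom|_{D_i}+\frac{i}{2\alpha_i}d\zeta_1\wedge d\bar\zeta_1+\frac12d(|\zeta_1|^2A).
\end{equation}
Here $\tau_i'$ is the pull-back of $\tau_i$ by the radial maps at the nodes of $D_i$. Near a node,
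\begin{equation}\label{eq:node}
\Psi=c\,d\zeta_1\wedge d\zeta_2,\qquad
\tom=\sum_{j=1,2}\frac{i}{2\alpha_j}d\zeta_j\wedge d\bar\zeta_j,
\end{equation}
for a constant $c\ne0$. These formulas define smooth positive triples across the axes, with the required symmetry.\hfill$\square$

\subsection{Proof of Lemma \ref{lem:section}}

We keep the notation of \S\ref{sec:proof-cone}. In cone charts, $g$ and $J$ are smooth across the axes. Along the axis corresponding to $D_i$, the axis and the fibres of $N_i$ are orthogonal and $\eta$-Lagrangian, by \eqref{eq:model} and \eqref{eq:node}.

In this proof, $C$ denotes constants depending only on the $\alpha_i$. Lengths are measured with $kg$, and all assertions hold once $k$ is large in terms of $\eps$ and $R$.

\subsubsection{The line bundle}

Near $D_i$ we have $\eta=d\lambda_i$, where $\lambda_i=\Re(\zeta_1\tau'_i)$. At a node, the two primitives differ by $d\Re(c\,\zeta_1\zeta_2)$. Let $h_1$ and $h_2$ be $\pm\frac12\Re(c\,\zeta_1\zeta_2)$, cut off along $D_1$ and $D_2$ respectively, and do this at each node. We obtain functions $h_i$ near $D_i$, vanishing on $D$, such that the forms $\lambda_i-dh_i$ patch to a primitive $\lambda$ of $\eta$ near $D$. All of these change sign with $\eta$.

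Real line bundles trivialized outside a compact set are classified by their Euler class in $H^2_c(U;\Z_w)$, where $\Z_w$ is the sign system of $\sqrt Q$. This group is finitely generated. Choose such bundles $E_1,\dots,E_b$, with compactly supported curvatures $-i\varpi_j$, whose classes span $H^2_c(U;\R_w)$. Then
\[
\eta=\sum t_j\varpi_j+d\mu,
\]
where $t_j\in\R$ and $\mu$ is a one-form, odd under the deck involution, which equals $\lambda$ near $D$.

Take the bundle $\bigotimes E_j^{\lfloor kt_j\rfloor}$ and subtract $ik\mu$ from its connection. The curvature is $-i(k\eta+\nu_k)$, where $\nu_k=\sum(\lfloor kt_j\rfloor-kt_j)\varpi_j$. On a fixed neighbourhood of $D$ the bundle is trivial, with connection $d-ik\lambda$. In a cone chart it therefore comes from a bundle on the polydisc on which $G$ acts, by complex conjugation when it reverses $\eta$. Invariant sections on the polydisc pull back to sections over $U$.

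\subsubsection{A section which does not vanish near $D$}

Let $d_i$ be the distance to $D_i$, and define
\[
s_0=\sum_i\chi(d_i/R)\,e^{-d_i^2/2}\,e^{-ikh_i}.
\]
At each point at most two terms are non-zero. If $D$ is empty then $s_0=0$.

In the frame $e^{-ikh_i}$ the connection is $d-ik\lambda_i$. In a cone chart, centred at any point of $D_i$, the rescaled geometry converges as $k\to\infty$ to the standard $\C^2=\{x+iy\}$, with $D_i=\{y=0\}$ and $k\lambda_i\to-\sum y_jdx_j$. The section $e^{-|y|^2/2}$ is holomorphic for the limiting connection. Hence $s_0$ and its first two derivatives are bounded by $C$, and
\[
|\bar\bd s_0|+|\nabla\bar\bd s_0|\le Ce^{-R^2/10}.
\]
All the $h_i$ vanish on $D$, so $s_0$ is real and at least $1$ there. Consequently there is a constant $c_0>0$, independent of $\eps$ and $R$, such that $|s_0|\ge3/4$ within distance $c_0$ of $D$.

\subsubsection{Peak sections}

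Cover $\tilde M$ by finitely many small cone charts and by ordinary charts relatively compact in $U$; for the latter $G$ is trivial. Let $\mathcal P\subset U$ be a maximal $1$-separated set. For $p\in\mathcal P$, choose a chart containing it well in its interior.

In this chart take normal coordinates $x\in\C^2$ about the image of $p$, complex linear at the origin, and use the radial gauge. On $\{|x|\le10R\}$ the metric, the almost complex structure and the connection converge smoothly, and uniformly in $p$, to the flat model of \cite{Don96}. The holomorphic sections of that model are $F(x)e^{-|x|^2/4}$ with $F$ holomorphic.

For a polynomial $F$ of degree at most $7$, sum the $G$-translates of
\[
\chi(|x|/R)\,F(x)\,e^{-|x|^2/4}
\]
and pull the result back to $U$. Call this section $\sigma_{p,F}$. It is real-linear in $F$. It and its first two derivatives are bounded by $C\|F\|$, and
\[
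|\bar\bd\sigma_{p,F}|+|\nabla\bar\bd\sigma_{p,F}|\le C\|F\|e^{-R^2/18}.
\]
We need two further properties.

\smallskip
\noindent\emph{Bounded overlap.} A cone chart identifies only points which differ by rotations through multiples of $\pi/\alpha_i$ in the fibres of the $N_i$. These rotations are isometries, and a point has at most $C$ images under them. Balls of radius $\rho\le10R$ have volume between $\rho^4/C$ and $C\rho^4$. So the support of $\sigma_{p,F}$ meets at most $CR^4$ of the unit balls centred on $\mathcal P$, and each such ball meets the supports belonging to at most $CR^4$ points $p$.

\smallskip
\noindent\emph{Prescribing one-jets.} Suppose $y$ is within distance $1$ of $p$ and at distance at least $c_0$ from $D$. Then the map
\begin{equation}\label{eq:jet}
F\mapsto(\sigma_{p,F}(y),\bd\sigma_{p,F}(y))\in\C^3
\end{equation}
has a right inverse of norm at most $C$.

To see this, let $\xi$ be the image of $y$ near the origin. There are at most three other points of its $G$-orbit in $\{|x|\le R\}$, and they are at distance at least $c_0$ from $\xi$. For each of them choose a complex affine function $\ell_j$ which vanishes there, equals $1$ at $\xi$, and has slope at most $1/c_0$. Take $F=L\prod\ell_j^2$ with $L$ affine. The non-trivial translates then vanish to second order at $\xi$, and the choice of $L$ prescribes \eqref{eq:jet}.

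\subsubsection{Transversality}

Choose polynomials $F_p$ independently and uniformly from the ball $\|F\|\le R^{-5}$, and put
\[
s=s_0+\sum_{p\in\mathcal P}\sigma_{p,F_p}.
\]
By bounded overlap, the sum and its first two derivatives are at most $C/R$. So, for large $R$, every choice satisfies (2), and $|s|\ge1/2$ within distance $c_0$ of $D$.

Let $\delta=R^{-20}$, and let $A_p$ be the event that $|s|+|\bd s|<\delta$ somewhere in the unit ball about $p$. This can only happen at distance at least $c_0$ from $D$. Cover that part of the unit ball by $C\delta^{-4}$ balls of radius $\delta$, with centres in it. If $A_p$ occurs, then $|s|+|\bd s|\le C\delta$ at one of the centres.

Fix all the polynomials other than $F_p$. By \eqref{eq:jet}, the value of $(s,\bd s)$ at a given centre is distributed in $\C^3$ with density at most $CR^{30}$. Hence
\[
\mathbf P(A_p)\le C\delta^{-4}\cdot\delta^6R^{30}=CR^{-10}.
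\]
By bounded overlap, $A_p$ shares variables with at most $CR^8$ other events.

The Lov\'asz local lemma \cite[Corollary 5.1.2]{AS16} concerns finitely many events of probability at most $\mathsf p$, each mutually independent of all but $\mathsf d$ of the others. It says that they can all be avoided if $e\,\mathsf p(\mathsf d+1)\le1$. This holds here for large $R$. The unit balls cover $U$, so (3) follows.

It remains to find a zero of $s$. If there were none, $\Im(\nabla s/s)$ would be a bounded one-form with differential $-(k\eta+\nu_k)$. The boundaries of small tubes about $D$ have volume tending to zero, so Stokes' theorem would give $\int_U(k\eta+\nu_k)\wedge\eta=0$. But this integral is positive for large $k$.\hfill$\square$

\subsection{Proof of Lemma \ref{lem:twist}}

Fix a point of $N$. Multiplying $\tom$ by a positive constant does not affect the signs in question. So we may suppose that $\tom=\langle I-,-\rangle$ at this point, where $I$ is an orthogonal complex structure for $kg$. By Lemma \ref{lem:cone}(2), $IJ+JI=O(\eps)$. The first derivatives of $\tom$ and $J$ tend to zero as $k\to\infty$, uniformly in the point, because these tensors are smooth in each chart of our finite cover.

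In normal coordinates and the radial gauge, write $s=F(x)e^{-|x|^2/4}$. By Lemma \ref{lem:section}, the two-jet of $F$ at the origin is within $Ce^{-R^2/20}+o(1)$ of a holomorphic two-jet. For large $R$ it satisfies
\begin{equation}\label{eq:sizes}
R^{-50}\le|F|\le2R^{-50},\qquad R^{-20}/C\le|F'|\le C,\qquad|F''|\le C.
\end{equation}

\subsubsection{The flat model}

Suppose first that the metric is flat, that $I$ and $J$ are constant and anticommute, and that $F$ is $J$-holomorphic. Let $\mathsf S$ be the Hessian of $u$. We have $X=In$. Consider $Z=An$, where $A$ is a constant orthogonal complex structure anticommuting with $I$. Then $[X,Z]=A\mathsf SX-I\mathsf SZ$, and since $AIA=I$ we obtain
\begin{equation}\label{eq:trace}
\tom([X,Z],Z)=\mathsf S(X,X)+\mathsf S(Z,Z).
\end{equation}
This applies to $V=Jn$ and to $W=JIn=JX$.

At the origin,
\[
\mathsf S(\xi,\xi)=\Re\Big(\frac{F''(\xi,\xi)}F-\frac{F'(\xi)^2}{F^2}\Big)-\frac{|\xi|^2}2,
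\qquad
\frac{F'(\xi)}F=\langle n,\xi\rangle+i\langle Jn,\xi\rangle.
\]
The first term of $\mathsf S$ has zero trace on $J$-complex lines. Also $F'(X)=0$ and $F'(V)/F=i|n|^2$. So \eqref{eq:trace} gives
\[
\tom([X,W],W)=-|n|^2,\qquad
\tom([X,V],V)\ge|n|^2\Big(|n|^2-1-2\frac{|F''|}{|F|}\Big).
\]
By \eqref{eq:sizes}, $|n|^2\ge R^{60}/C$ and $|F''|/|F|\le CR^{50}$. For large $R$, the first quantity is at most $-1$ and the second is at least $1$.

\subsubsection{The error}

In general, the two quantities are fixed rational functions of the two-jet of $F$ and the one-jets of the metric, $\tom$ and $J$. All these jets are bounded. The denominators are controlled by powers of $|F|$ and $|n|$, which are bounded below by fixed powers of $R^{-1}$. So the quantities differ from their values in a flat model by at most
\[
CR^{a}\big(\eps+e^{-R^2/20}+o(1)\big),
\]
where $a$ is an absolute constant and $o(1)\to0$ as $k\to\infty$. Since $C$ does not depend on $\eps$, we can make this less than $1$ by choosing $R$, then $\eps$, and then $k$.\hfill$\square$

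\subsection{Proof of Theorem \ref{thm:geometric}}

Choose $R,\eps,k$ as in Lemma \ref{lem:twist}, and write $r=R^{-50}$. The set $\{|s|\le2r\}$ is compact in $U$ and contains a zero of $s$. The function $|s|$ has no critical points on $\{0<|s|\le2r\}$. As $U$ is connected, $|s|$ takes every value in $[r,2r]$.

Let $v$ be a smooth non-decreasing function of $|s|$ which equals $|s|/r-1$ near $N$, and is constant for $|s|$ near $0$ and for $|s|\ge1/2$. It extends smoothly to $M$, and $v^{-1}([0,1])=N$. By Lemma \ref{lem:cone}, there is a K\"ahler form $\omega'$ on $M$, cohomologous to $\omega$, which equals $\tom$ near $N$.

\subsubsection{An invariant cone field}

The vectors $X,V,W$ form a basis of $\ker du$. Indeed, $X$ and $V$ are almost orthogonal, and $W$ is non-zero and orthogonal to both. For $\xi=aV+bW$ modulo $X$, define
\[
\mathsf q(\xi)=\frac{\tom(V,\xi)\,\tom(\xi,W)}{\tom(V,W)}=ab\,\tom(V,W).
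\]
This does not depend on the common sign of $V$ and $W$.

Let $\xi_t$ be transported by the linearized flow of $X$. Then $\frac d{dt}\tom(\xi_t,Z)=\tom(\xi_t,[X,Z])$ for every vector field $Z$. It follows that
\[
\frac d{dt}\mathsf q(\xi_t)=
\begin{cases}
\phantom{-}a^2\,\tom([X,V],V)&\text{when }b=0,\\
-b^2\,\tom([X,W],W)&\text{when }a=0.
\end{cases}
\]
By Lemma \ref{lem:twist}, $\mathsf q(\xi_t)$ is strictly increasing whenever it vanishes, unless $\xi_t$ is a multiple of $X$. So $\{\mathsf q>0\}$ is invariant under the forward flow, and $\{\mathsf q<0\}$ is invariant under the backward flow.

\subsubsection{Bounding the phase}

On each level set in $N$, the flow of $h\circ v$ is the flow of $X$ run at a constant speed. According to the sign of this speed, choose $\xi_0$ in the appropriate cone. Then $\mathsf q(\xi_t)\neq0$ for all $t\ge0$, where $\xi_t$ is now transported by the flow of $h\circ v$. This flow also transports the Lagrangian planes $\ell_t=\operatorname{span}(X,\xi_t)$.

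We have $\eta(X,V)=\langle JX,Jn\rangle=0$ and $\eta(X,W)=|W|^2$, with $\eta$ rescaled by $k$. Since $b\ne0$ along the orbit, $\eta$ does not vanish on $\ell_t$. Thus $\Psi(\ell_t)^2$ never lies in $(-\infty,0]$, and its argument is bounded.

Finally we compare $\Psi^2$ with $Q$. The three forms of a positive triple cannot all vanish on a plane, because a decomposable bivector has square zero. So, during the deformation in Lemma \ref{lem:cone}(1), the complex form never vanishes on a Lagrangian plane. Hence $\arg Q-\arg\Psi^2$ lifts to a continuous real function on the Lagrangian Grassmannian bundle of $U$. This function is bounded over the compact set $N$, so $\arg Q(\ell_t)$ is bounded.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:main}}

Cohomologous K\"ahler forms are isotopic, so we may replace $\omega$ by the form $\omega'$ of Theorem \ref{thm:geometric}. Suppose $h$ attains its minimum on a non-trivial subinterval of $[0,1]$. Then Proposition \ref{prop:floer} gives $c(1,h\circ v)=\min h$. Every $h$ in the statement is a uniform limit of such functions, so the formula holds in general by \ref{F:basic}. Applying it to $h$ and $-h$ gives the formula for $\gamma$.\hfill$\square$

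\subsection{Proof of Theorems \ref{thm:aspherical} and \ref{thm:rational}}

A K\"ahler surface with $b_1=0$ and $H^0(M,K^2)=0$ is projective, and it is rational by Castelnuovo's criterion \cite{BHPV04}. Rational surfaces are simply connected, so $\omega$ does not vanish on their $\pi_2$. In view of Theorem \ref{thm:main}, only the case $b_1>0$ remains for either theorem. We recall the argument.

By Hodge theory there is a non-zero holomorphic one-form $\beta$ whose real part has integer periods. Write $\Re\beta=df$, with $f:M\to\R/\Z$. Let $H=h\circ f$, where $h$ is a bump function supported in an interval of regular values of $f$, with critical values $0$ and $1$ only. The closed form $\Im\beta$ evaluates to $h'(f)|df|^2$ on the Hamiltonian vector field of $H$. So no non-constant closed orbit is contractible.

In characteristic zero, Usher \cite[Proposition 4.1]{Ush10} shows that an autonomous Hamiltonian without non-constant contractible closed orbits has $c(1,H)=\min H$. Applying this to $\pm tH$ gives $\gamma(tH)=t$, which proves Theorem \ref{thm:rational}.

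If $\omega$ vanishes on $\pi_2(M)$, then over any field $c(1,tH)$ is the action of a contractible orbit, so it lies in $\{0,t\}$. It is continuous in $t$ and vanishes for small $t$, so it always vanishes. Likewise $c(1,-tH)=-t$. This proves Theorem \ref{thm:aspherical}.\hfill$\square$

\appendix
\section{Floer cohomology review}\label{sec:floer}

We use cohomological conventions, as in \cite{AACS25}, with the Novikov completion of \cite{HS95}. The Hamiltonian vector field is defined by $\omega(X_H,-)=-dH$, and Floer's equation is
\[
\bd_s\mathbf u+J_t(\bd_t\mathbf u-X_H)=0.
\]
The input is at $s=+\infty$ and the output at $s=-\infty$. The differential raises the action by the energy of the cylinder. A constant orbit $x$ with its constant capping has action $\int H_t(x)\,dt$.

The action of a chain is the least action of its terms. The number $c(1,H)$ is the supremum of the actions of cycles representing the image of the unit under the isomorphism of \cite{PSS96}. For autonomous $H$, the spectral norm is $\gamma(H)=-c(1,H)-c(1,-H)$. We use the following standard facts.

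\begin{enumerate}
\renewcommand{\theenumi}{(F\arabic{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\item\label{F:basic} The number $c(1,H)$ is invariant under symplectomorphisms, monotone in $H$, and $1$-Lipschitz for the uniform norm. It is at least $\min H$. If $\omega$ vanishes on $\pi_2(M)$, it is the action of a contractible orbit, and it equals $\min H$ when $H$ is autonomous and $C^2$-small. See \cite{Sch00,Oh05}.

\item\label{F:depth} The boundary depth is at most the Hofer norm \cite[Corollary 1.5]{Ush13}. So there is a constant $E$, independent of the almost complex structure, such that every boundary of action at least $0$ has a primitive of action at least $-E$.

\item\label{F:unit} Suppose $H_t\ge0$ vanishes only at $x_0$, and near $x_0$ is autonomous with small positive definite Hessian. Then the unit has a representative of action at least $0$ in which $x_0$, with its constant capping, has coefficient one.

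Indeed, define the map of \cite{PSS96} with a monotone cut-off of $H$. The energy identity shows that every output has action at least $0$, with equality only for the constant solution at $x_0$. This solution has index zero, and it is regular by the same identity for the linearized equation.

\item\label{F:index} Let $\kappa$ be a section of $K^m$, and let $y$ be a one-periodic orbit avoiding its zeros. The \emph{mean index} is
\[
\Delta_\kappa(y)=\lim_{T\to\infty}\frac{1}{m\pi T}\Big[\arg\kappa(d\phi^t\ell)\Big]_{t=0}^{t=T}.
\]
It does not depend on the Lagrangian plane $\ell$, and it is continuous in the linearized flow. If $y$ is non-degenerate, the Conley--Zehnder index relative to $\kappa$ defines a rational number $\deg_\kappa(y)$. This is the Morse index at a critical point of a $C^2$-small function, and in dimension four $\deg_\kappa(y)\ge-|\Delta_\kappa(y)|$; see \cite{SZ92}. A cylinder $\mathbf u$ with input $y$ and output $x$ has
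\begin{equation}\label{eq:index}
\operatorname{ind}(\mathbf u)=\deg_\kappa(x)-\deg_\kappa(y)-\tfrac2m\,\mathbf u\cdot\operatorname{div}\kappa.
\end{equation}
\end{enumerate}

\end{document}
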